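# Communication is bounded by less than the root of rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Boolean matrix of real rank $r$ contains a monochromatic rectangle of density $\exp(-O(r^{0.499}))$. Consequently its deterministic communication complexity is $O(r^{0.499})$. The best previous bound towards the log-rank conjecture was $O(\sqrt r)$.

## 1. Introduction

The log-rank conjecture of Lovász and Saks [LS88] asserts that a Boolean matrix of real rank $r$ has deterministic communication complexity $(\log r)^{O(1)}$. Lovett [Lov16] proved the upper bound $O(\sqrt r\log r)$. Sudakov and Tomon [ST23] improved it to $O(\sqrt r)$, which has remained the record (see [Zha26]). The best lower bound is $\Omega(\log^2 r)$, due to Pabbaraju [Pab26], who sharpened a result of Göös, Pitassi and Watson [GPW18].

There are two known reasons to regard the square root as a barrier. Hunter, Milojević, Sudakov and Tomon [HMST24] showed that nonnegative *integer* matrices with average entry at most $1/2$ have all-zero rectangles of density $\exp(-O(\sqrt r))$, and that this is optimal for that class. Singer and Sudan [SS22] observed that passing the barrier would give the first nontrivial biclique bounds for point-hyperplane configurations with a parallel 3-partition.

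We improve the exponent.

**Theorem 1.** Let $Z\in\{0,1\}^{X\times Y}$ have real rank $r\ge1$, and suppose at least half of its entries are $0$. Then $Z$ vanishes on a rectangle $X'\times Y'$ with
$$|X'|\ge e^{-O(r^{0.499})}|X|,\qquad |Y'|\ge e^{-O(r^{0.499})}|Y|.$$

Following [SS22], a *parallel $j$-partition* of a point-hyperplane configuration is a partition of the hyperplanes into blocks of at most $j$ parallel hyperplanes, such that each block covers all the points.

**Corollary 2.**

1. A Boolean matrix of rank $r$ has deterministic communication complexity $O(r^{0.499})$.
2. A graph whose adjacency matrix has rank $r$ has chromatic number at most $\exp(O(r^{0.499}))$.
3. If $n$ points and $m$ hyperplanes in $\mathbb R^d$ have a parallel 2-partition, their incidence graph contains a biclique with at least $e^{-O(d^{0.499})}mn$ edges. For a parallel 3-partition the bound is $e^{-O(d^{0.998})}mn$.

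For parallel 3-partitions the bound in [SS22] is $e^{-O(d)}mn$. We have not optimized our exponent, and the log-rank conjecture itself remains open.

### Outline

Suppose there is no large zero rectangle. In Section 3 a variational problem produces a product measure under which the centered matrix $A$ is stable under reweighting of its rows and columns.

We then study exact polynomial identities for the difference $A_{x'}-A_x$ of two rows, written in coordinates centered at $x$. Section 4 shows, by an entropy argument, that in a stable matrix such an identity cannot have both a small quadratic part and a moderately small cubic part.

The equation $Z(x,y)^2=Z(x,y)$ supplies a purely quadratic identity that is only slightly too large to contradict this. In Section 6 we substitute that identity into itself. This converts essentially all of its quadratic part into a harmless cubic part, except on a subspace of dimension slightly above $\sqrt r$. The exceptional part is small by a convex-geometric estimate proved in Section 5.

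Several ideas have precedents. Entropy-bounded reweighting appears in [BKS17], and the very sparse case is due to [GL14]. We use the "pretty good measurement" of [HW94] and a form of Eldan's stochastic localization [Eld13]. The self-substitution is inspired by the chain derivations of Kothari and Manohar [KM24].

## 2. Conventions and tools

Put $d=r+1$. A Boolean matrix of rank $r$ has at most $2^r$ distinct rows and at most $2^r$ distinct columns, so we may assume that $d$ is large. Logarithms are natural. We write $a\lesssim b$ if $a\le C(\log d)^Cb$ for an absolute constant $C$.

The parameters are
$$M=d^{1/962},\qquad L=M^{480},\qquad\text{so that}\quad\sqrt d=LM,$$
$$k=LM^{-7.2},\qquad \varepsilon=M^{-2.1},\qquad t=\lceil LM^{21.6}\rceil,\qquad \tau=LM^{-49.4}.$$
Since $480/962<0.499$, we have $L\log d=O(r^{0.499})$.

We write $|\cdot|$ for Hilbert space norms and $\|\cdot\|_m$ for $L^m$ norms. The operator, Frobenius and trace norms are $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_*$. Recall that $\|ST\|_*\le\|S\|_F\|T\|_F$. Relative entropy is $D(\cdot\|\cdot)$. For signed measures we put $Z(\mu,\nu)=\sum_{x,y}\mu(x)\nu(y)Z(x,y)$, and we identify a point with its point mass. Finally,
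$$\varphi(z)=z-1-\log z,\qquad\text{which satisfies}\quad\varphi(z)\ge(\sqrt z-1)^2.$$

We use four standard results.

**(T1) Pisier's inequality** [Pis89, Theorem 2.5, with John's theorem]. Let $E$ be a normed space of dimension at most $d$, let $g$ be a standard Gaussian vector, and let $F$ be an $E$-valued function. Then
$$\Big\|\sum_i g_i\,\mathbb E[g_iF(g)]\Big\|_{L^2(E)}\le O(\log d)\,\|F(g)\|_{L^2(E)}.$$

**(T2) Sudakov's inequality** [LT91, Theorem 3.18]. A finite set $S\subset\mathbb R^t$ can be covered by $N$ balls of radius $\beta$, where $\log N=O\big(\beta^{-2}(\mathbb E\max_{u\in S}|\langle g,u\rangle|)^2\big)$.

**(T3) Von Neumann entropy** [NC00, Chapters 11 and 12]. For positive semidefinite $\rho$ of trace one, let $\mathsf S(\rho)=-\operatorname{tr}\rho\log\rho$. This function is concave. It is at least $-\log\operatorname{tr}\rho^2$ and at most the Shannon entropy of the diagonal of $\rho$. *Holevo's bound* states that if $u_x$ are unit vectors, $x$ is random, and $x'$ is drawn with probability $u_x(x')^2$, then $I(x;x')\le\mathsf S(\mathbb E\,u_xu_x^{\mathsf T})$.

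**(T4) The innovation theorem** [LiS01, Chapter 7]. Let $y$ take finitely many values, let $z_y$ be vectors, and let $O_s=sz_y+W_s$, where $W$ is a standard Brownian motion independent of $y$. Then
$$O_s-\int_0^s\mathbb E[z_y\mid O_{[0,u]}]\,du$$
is a standard Brownian motion. Moreover, the Cameron–Martin formula gives $I(y;O_{[0,\tau]})\le\frac\tau2\mathbb E|z_y|^2$.

## 3. A stable pair of measures

Choose an $r\times r$ submatrix of $Z$ with maximal absolute determinant, and express every column of $Z$ in terms of the corresponding $r$ columns. By Cramer's rule,
$$Z(x,y)=\langle\xi(x),\zeta(y)\rangle\qquad\text{with}\quad\xi(x),\zeta(y)\in[-1,1]^r.$$
Append a coordinate $1$ to obtain $\bar\xi(x),\bar\zeta(y)\in[-1,1]^d$. Put $\eta=d^{-10}$ and $\lambda=1/(200\,d\log d)$. For distributions $\mu$ on $X$ and $\nu$ on $Y$, let
$$\Omega(\mu)=\eta I+\mathbb E_\mu\bar\xi\bar\xi^{\mathsf T},\qquad \Omega(\nu)=\eta I+\mathbb E_\nu\bar\zeta\bar\zeta^{\mathsf T}.$$
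Let $\mu_0,\nu_0$ be uniform, and let $(\mu_1,\nu_1)$ minimize
$$\Phi(\mu,\nu)=\log\big(Z(\mu,\nu)+\eta\big)+\lambda\log\det\Omega(\mu)+\lambda\log\det\Omega(\nu)+\frac{D(\mu\|\mu_0)+D(\nu\|\nu_0)}L.$$

Each determinant lies in $[\eta^d,(1+\eta)^d]$, so each determinant term varies by at most $0.06$. Comparing with $(\mu_0,\nu_0)$ gives
$$p_1:=Z(\mu_1,\nu_1)\le0.57,\qquad D(\mu_1\|\mu_0)+D(\nu_1\|\nu_0)=O(L\log d).$$

**The sparse case.** Suppose $p_1\le1/(4d)$. The set $X'=\{x:Z(x,\nu_1)\le1/(2d)\}$ has $\mu_1(X')\ge1/2$. Choose at most $r$ rows of $X'$ that span all its rows, and let $Y'$ be their common zero set. Then $\nu_1(Y')\ge1/2$, and $Z$ vanishes on $X'\times Y'$. We have
$$D(\mu_1\|\mu_0)\ge\mu_1(X')\log\frac1{\mu_0(X')}-\log2,$$
and likewise for $Y'$. So both sets have uniform measure $e^{-O(L\log d)}$, and Theorem 1 holds.

**From now on we assume $p_1>1/(4d)$ and derive a contradiction.**

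**Lemma 3.** There are distributions $\mu,\nu$ with the following properties, where $p=Z(\mu,\nu)$, $a(x)=Z(x,\nu)$ and $b(y)=Z(\mu,y)$.

- **(S0)** We have $1/(5d)\le p\le0.6$. On the supports of $\mu$ and $\nu$, both $a(x)$ and $b(y)$ equal $p(1+O(L^{-1/4}))$.
- **(S1)** For all distributions $\mu',\nu'$ on these supports,
$$Z(\mu'-\mu,\nu'-\nu)\ge-\frac{2p}L\big(D(\mu'\|\mu)+D(\nu'\|\nu)+3\big).$$
- **(S2)** For all such $\mu'$,
$$\operatorname{tr}\varphi\big(\Omega(\mu)^{-1/2}\Omega(\mu')\Omega(\mu)^{-1/2}\big)\lesssim\frac dL\big(D(\mu'\|\mu)+1\big),$$
and likewise for $\nu'$.

*Proof.* The minimizer has full support, because relative entropy has infinite slope at the boundary and the other terms are smooth. So the derivative of $\Phi$ vanishes there.

Put $z=(Z(\mu',\nu')+\eta)/(p_1+\eta)$ and $N_X=\Omega(\mu_1)^{-1/2}\Omega(\mu')\Omega(\mu_1)^{-1/2}$, and define $N_Y$ similarly. In the inequality $\Phi(\mu',\nu')\ge\Phi(\mu_1,\nu_1)$, subtract from each term its linearization at $(\mu_1,\nu_1)$. This gives
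$$\varphi(z)+\lambda\operatorname{tr}\varphi(N_X)+\lambda\operatorname{tr}\varphi(N_Y)\le\frac{Z(\mu'-\mu_1,\nu'-\nu_1)}{p_1+\eta}+\frac{D(\mu'\|\mu_1)+D(\nu'\|\nu_1)}L.\tag{1}$$
All terms on the left are nonnegative.

Take $\nu'=\nu_1$, and let $\mu'$ be $\mu_1$ conditioned on the rows for which $(Z(x,\nu_1)+\eta)/(p_1+\eta)$ exceeds $1+L^{-1/4}$. Then $\varphi(z)\ge L^{-1/2}/4$, so by (1) these rows have measure at most $e^{-\sqrt L/4}$. The same holds for rows where the ratio is below $1-L^{-1/4}$, and for columns. Delete all these rows and columns, and let $\mu,\nu$ be the conditioned measures.

The measures change by at most $d^{-100}$ in total variation, which gives (S0). On the new support, $D(\mu'\|\mu_1)\le D(\mu'\|\mu)+1$, and likewise for $\nu'$. Replacing $\mu_1,\nu_1$ by $\mu,\nu$ changes $Z(\mu'-\mu_1,\nu'-\nu_1)$ by $O(d^{-100})$. Since $\Omega\succeq\eta I$, it changes
$$\operatorname{tr}\varphi(N_X)=\operatorname{tr}\big(\Omega(\mu_1)^{-1}\Omega(\mu')\big)-d-\log\det\Omega(\mu')+\log\det\Omega(\mu_1)$$
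by $O(d^{-70})$. Now (S1) follows from (1). Property (S2) follows from (1) with $\nu'=\nu_1$, or with $\mu'=\mu_1$. ∎

Replace $X,Y$ by the supports of $\mu,\nu$. Unless stated otherwise, expectations are taken with respect to these measures. Define
$$q(x,y)=a(x)+b(y)-p,\qquad A(x,y)=\frac{Z(x,y)-q(x,y)}{\sqrt p}=\frac{\langle\xi(x)-\mathbb E\xi,\ \zeta(y)-\mathbb E\zeta\rangle}{\sqrt p}.$$
The matrix $A$ has rank at most $r$, and its rows and columns have mean zero. Its entries are bounded by $p^{-1/2}$, since $0\le q\le1$. For distributions $\mu',\nu'$ we have $\sqrt p\,A(\mu',\nu')=Z(\mu'-\mu,\nu'-\nu)$.

Denote the rows by $A_x\in L^2(\nu)$ and the columns by $A^y\in L^2(\mu)$. We view $A$ as the operator $(Ag)(x)=\langle A_x,g\rangle$ from $L^2(\nu)$ to $L^2(\mu)$. Put
$$\Sigma_{\mu'}=(\mathbb E_{\mu'}A_x\otimes A_x)^{1/2},\qquad \tilde\Sigma_{\nu'}=(\mathbb E_{\nu'}A^y\otimes A^y)^{1/2},\qquad \Sigma=\Sigma_\mu.$$
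The operator $\Sigma^2=A^*A$ has kernel $\Gamma(y,y')=\langle A^y,A^{y'}\rangle$.

**Lemma 4.**

**(a)** All $|A_x|^2$ and $|A^y|^2$ lie in $[1/3,2]$. In particular $\|\Sigma\|_F^2\le2$.

**(b)** For every $m\ge1$, the functions $\langle A_x,A_{x'}\rangle$ on $X\times X$ and $\Gamma$ on $Y\times Y$ have $L^m$ norm $O(m/L)$.

**(c)** $\|A\|\lesssim\sqrt p/L$, and $p\gtrsim M^{-2}$.

**(d)** For every $\mu'$ there is an operator $J$ with $\|J\|\le1$ and
$$\|\Sigma_{\mu'}-\Sigma J\|_F\lesssim M\sqrt{(D(\mu'\|\mu)+1)/L}.$$
The analogous statement holds for $\tilde\Sigma_{\nu'}$ and $\tilde\Sigma_\nu$.

**(e)** If $\nu'\le d^3\nu$ is a distribution and $f:Y\to[-1,1]$, then for every $\mu'$,
$$\big|\mathbb E_{\mu'\times\nu'}\sqrt p\,A(x,y)f(y)\big|\le\sqrt p\,A(\mu',\nu')+O\Big(\frac{D(\mu'\|\mu)+\log d}L\Big).$$

*Proof.* (a) Since $(Z-q)^2=Z(1-2q)+q^2$, property (S0) shows that each squared norm is $1-p+O(L^{-1/4})$.

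(b) Let $\|g\|_\infty\le1$. Apply (S1) with $\nu'=(1-(g-\mathbb Eg)/2)\nu$ and with $\mu'$ equal to $\mu$ conditioned on $\{Ag\ge u\}$. Here $D(\nu'\|\nu)\le1$ and $A(\mu',\nu')\le-u/2$. Therefore
$$\mu(Ag\ge u)\le\exp\big(4-uL/(4\sqrt p)\big).$$
The same holds for $-g$. Hence, for all $g$,
$$\|Ag\|_m=O(m\sqrt p/L)\,\|g\|_\infty.\tag{2}$$
By symmetry, (2) also holds for $A^*$. Taking $g$ to be a row or a column of $A$ proves (b).

(c) Let $m=\lceil2\log d\rceil+1$ and $\|g\|_m=1$. The part of $g$ where $|g|>e$ has $L^1$ norm at most $e^{1-m}\le d^{-2}$. Its image under $A$ is therefore bounded pointwise by $d^{-2}p^{-1/2}\le\sqrt p/L$. Applying (2) to the rest of $g$ gives $\|A\|_{L^m\to L^m}\lesssim\sqrt p/L$, and the same bound holds for $A^*$. Since $\|A\|^2$ is an eigenvalue of $A^*A$, the first claim follows. The second follows from $1/3\le\|A\|_F^2\le d\|A\|^2$.

(d) We have $A_x=F\bar\xi(x)$ for a linear map $F$ with $\|F\|_F^2=O(d^3)$. Write $\Omega=\Omega(\mu)$ and $N=\Omega^{-1/2}\Omega(\mu')\Omega^{-1/2}$, and put
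$$F_0=F(\Omega-\eta I)^{1/2},\qquad F_1=F\Omega^{1/2}N^{1/2}.$$
Then $F_0F_0^*=\Sigma^2$ and $F_1F_1^*\succeq\Sigma_{\mu'}^2$. So $F_0=\Sigma J_0$ and $\Sigma_{\mu'}=F_1J_1$ for some contractions $J_0,J_1$. With $J=J_0J_1$, it suffices to bound $\|F_1-F_0\|_F$.

We have $\|F\Omega^{1/2}-F_0\|_F\le\sqrt\eta\,\|F\|_F\le d^{-3}$. Together with (c), this gives $\|F\Omega^{1/2}\|\lesssim1/L$. Thus
$$\|F_1-F_0\|_F\lesssim L^{-1}\|N^{1/2}-I\|_F+d^{-3}.$$
Now use $\|N^{1/2}-I\|_F^2\le\operatorname{tr}\varphi(N)$ and (S2). The proof for columns is the same.

(e) Each of the nonnegative measures $(1\pm f)\nu'$ has some mass $c\le2$. If $c>0$, its normalization has density at most $2d^3/c$ with respect to $\nu$. By (S1),
$$\sqrt p\,A\big(\mu',(1\pm f)\nu'\big)\ge-\frac{2c}L\Big(D(\mu'\|\mu)+\log\frac{2d^3}c+3\Big).$$
The two signs give the claim. ∎

Finally, merge identical rows of $Z$ and add their weights. A distribution on the merged rows lifts to one with the same relative entropy. So (S0), (S1) and Lemma 4 remain valid, and we use nothing else from this section.

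## 4. A lower bound for polynomial identities between rows

Let $V\subset L^2(\nu)$ be the span of the rows of $A$ and the constant function $\mathbf 1$. Then $\dim V\le d$. Let $\theta:X\to V$ be any injective map with $\mathbb E|\theta|^2\le3$.

A *representation at $x$* is a pair of linear maps $Q^{(j)}:V^{\otimes j}\to L^2(\nu)$, $j=2,3$, such that for every $x'\in X$,
$$A_{x'}-A_x=Q^{(2)}\delta^{\otimes2}+Q^{(3)}\delta^{\otimes3},\qquad\text{where }\delta=\theta(x')-\theta(x).$$

**Proposition 5.** There are linear maps $U_x:L^2(\nu)\to\mathbb R^X$ such that
$$\frac Lk\lesssim\mathbb E\|U_x\Sigma\|_*+M\sqrt{k/L}\,\big(\mathbb E\|U_x\|_F^2\big)^{1/2},\tag{3}$$
and such that every representation at $x$ satisfies
$$\|U_x\|_F\lesssim1+\sum_{j=2}^3\frac{\|Q^{(j)}\|_F}{k^{j/2}},\qquad \|U_x\Sigma\|_*\lesssim1+\sum_{j=2}^3\frac{\|\Sigma Q^{(j)}\|_*}{k^{j/2}}.\tag{4}$$

*Proof.* Put $\ell=k\log d$ and $\sigma^2=\mathbb E|A_x|^2\in[1/3,2]$. For $0\le s\le\ell$, define
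$$z_s(x)=(\sqrt k\,\theta(x),\sqrt s\,A_x)\in V\oplus V,\qquad K_s(x,x')=e^{-|z_s(x)-z_s(x')|^2/2},$$
$$\rho_s(x,x')=\sqrt{\mu(x)\mu(x')}\,K_s(x,x'),\qquad h(s)=\mathsf S(\rho_s).$$
A Gaussian kernel on distinct points is positive definite. So $\rho_s$ is a positive definite matrix of trace one, and $h$ is smooth.

**Step 1: $h(s)=O((k+s)\log d)$.** Regard $z=z_s(x)$ as a vector in $\mathbb R^{2d}$. Then $K_s$ is the Gram matrix of the unit vectors
$$\phi_x=\big(e^{-|z|^2/2}z^\alpha/\sqrt{\alpha!}\big)_{\alpha\in\mathbb N^{2d}}.$$
Hence $\rho_s$ has the same nonzero eigenvalues as $\mathbb E\,\phi_x\otimes\phi_x$. The diagonal of that operator is the law of a random multi-index $\alpha$ with $\mathbb E\sum_i\alpha_i=\mathbb E|z_s|^2\le3k+2s$. Apply Gibbs' inequality with the weights $(4d)^{-\sum_i\alpha_i}$, whose sum is at most $2$. It bounds the entropy of $\alpha$ by $(3k+2s)\log(4d)+\log2$. The claim follows from (T3).

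**Step 2: $h(\ell)\ge2\sigma^2\ell\log(L/\ell)-O(\ell)$.** Let $w_n(x)$ be the probability that a Poisson variable of mean $\ell|A_x|^2$ equals $n$. Let $c(x,x')=\langle A_x,A_{x'}\rangle/(|A_x||A_{x'}|)$. Expanding the exponential gives
$$K_\ell(x,x')=\sum_{n\ge0}K_0(x,x')\sqrt{w_n(x)w_n(x')}\;c(x,x')^n.$$
Each summand is a positive semidefinite kernel. So $\rho_\ell=\sum_n\bar w_n\rho^{(n)}$, where $\bar w_n=\mathbb Ew_n(x)$ and each $\rho^{(n)}$ is positive semidefinite of trace one. By Lemma 4(a) and (b), with the convention $0^0=1$,
$$\operatorname{tr}(\rho^{(n)})^2\le\bar w_n^{-2}\,\mathbb E\,c(x,x')^{2n}\le\bar w_n^{-2}(Cn/L)^{2n}.$$
Let $N$ have law $(\bar w_n)$ and Shannon entropy $H(N)$. By (T3),
$$h(\ell)\ge2\,\mathbb E\Big[N\log\frac L{CN}\Big]-2H(N).$$
Here $\mathbb EN=\sigma^2\ell$ and $\mathbb E[N\log(N/\ell)]\le\mathbb EN^2/\ell=O(\ell)$. Also $H(N)\le\mathbb EN+1$, by Gibbs' inequality with the weights $e^{-n}$. This proves the claim.

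**Step 3: differentiation.** By Step 1, $h(0)=O(\ell)$. The mean value theorem therefore gives an $s\in(0,\ell)$ with
$$h'(s)\ge2\sigma^2\log(L/\ell)-O(1).$$
Fix this $s$, and write $\rho=\rho_s$ and $K=K_s$.

For $w\in L^2(\nu)$, let $\mathsf A_w$ be the diagonal $X\times X$ matrix with entries $\langle A_x,w\rangle$. Sums over $w$ will run over an orthonormal basis of $L^2(\nu)$. Let $\kappa_i$ and $f_i$ be the eigenvalues and orthonormal eigenvectors of $\rho$, and put $W_{ij}=\sum_w\langle f_i,\mathsf A_wf_j\rangle^2$. We have
$$\frac{d\rho}{ds}=\sum_w\Big(\mathsf A_w\rho\,\mathsf A_w-\tfrac12\mathsf A_w^2\rho-\tfrac12\rho\,\mathsf A_w^2\Big),\qquad h'(s)=-\operatorname{tr}\Big(\frac{d\rho}{ds}\log\rho\Big).$$
It follows that
$$h'(s)=\sum_{i,j}\kappa_iW_{ij}\log\frac{\kappa_i}{\kappa_j},\qquad\text{while}\qquad\sum_{i,j}\kappa_iW_{ij}=\sum_w\operatorname{tr}(\rho\,\mathsf A_w^2)=\sigma^2.$$
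By Jensen's inequality,
$$\sum_{i,j}\kappa_iW_{ij}\Big(\frac{\kappa_i}{\kappa_j}\Big)^{1/2}\ge\sigma^2e^{h'(s)/(2\sigma^2)}\gtrsim\frac Lk.\tag{5}$$

**Step 4: proof of (3).** Let $e_x$ be the standard basis vectors of $\mathbb R^X$. Define
$$U_xw=\frac{\rho^{-1/2}\mathsf A_w\rho\,e_x}{\sqrt{\mu(x)}},\qquad T_xw=\frac{\mathsf A_w\rho^{1/2}e_x}{\sqrt{\mu(x)}},\qquad \pi_x(x')=\frac{\langle e_{x'},\rho^{1/2}e_x\rangle^2}{\mu(x)}.$$
Then
$$\mathbb E\operatorname{tr}(T_x^*U_x)=\sum_w\operatorname{tr}\big(\rho^{3/2}\mathsf A_w\rho^{-1/2}\mathsf A_w\big),$$
which is the left side of (5).

Each $\pi_x$ is a probability distribution, $\mathbb E\pi_x=\mu$, and $T_x^*T_x=\Sigma_{\pi_x}^2$. Let $J_x$ be given by Lemma 4(d) for $\mu'=\pi_x$. Then
$$\operatorname{tr}(T_x^*U_x)\le\|U_xT_x^*\|_*=\|U_x\Sigma_{\pi_x}\|_*\le\|U_x\Sigma\|_*+\|U_x\|_F\,\|\Sigma_{\pi_x}-\Sigma J_x\|_F.$$
Holevo's bound for the unit vectors $\rho^{1/2}e_x/\sqrt{\mu(x)}$, together with Step 1, gives $\mathbb E\,D(\pi_x\|\mu)\le h(s)\lesssim k$. Hence $\mathbb E\|\Sigma_{\pi_x}-\Sigma J_x\|_F^2\lesssim M^2k/L$. Averaging over $x$ and applying Cauchy–Schwarz proves (3).

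**Step 5: proof of (4).** Fix $x$. For $F:X\to\mathbb R$, let
$$\Lambda F=\rho^{-1/2}\operatorname{diag}(F)\,\rho\,e_x/\sqrt{\mu(x)}.$$
Then $|\Lambda F|^2=g^{\mathsf T}K^{-1}g$, where $g(x')=F(x')K(x,x')$. Expanding the kernel around $x$ gives
$$K(x',x'')=\sum_{j\ge0}\langle\psi_j(x'),\psi_j(x'')\rangle,\qquad \psi_j(x')=K(x,x')\frac{(z_s(x')-z_s(x))^{\otimes j}}{\sqrt{j!}}.$$

Suppose $F(x')=\langle S,\delta^{\otimes j}\rangle$ with $S\in V^{\otimes j}$. Then $g=\langle S',\psi_j(\cdot)\rangle$ for a tensor $S'$ with $|S'|^2=j!\,k^{-j}|S|^2$. Therefore $gg^{\mathsf T}\preceq|S'|^2K$, which means $|\Lambda F|\le|S'|$. So the linear map $\Lambda_j:S\mapsto\Lambda F$ has norm at most $\sqrt{j!}\,k^{-j/2}$. The case $j=0$ gives $|\Lambda1|\le1$.

By definition, $U_xw$ is the image under $\Lambda$ of the function $x'\mapsto\langle A_{x'},w\rangle$. A representation at $x$ therefore yields
$$U_xw=\langle A_x,w\rangle\,\Lambda1+\sum_{j=2}^3\Lambda_j\,(Q^{(j)})^*w.$$
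The first term is a rank-one operator of norm $O(1)$. Both bounds in (4) follow. ∎

## 5. Products of low-dimensional features

For $u\in L^2(\mu)$ and $S\in\mathbb R^t\otimes\mathbb R^t$, we regard $u\otimes S$ as a rank-one operator from $\mathbb R^t\otimes\mathbb R^t$ to $L^2(\mu)$.

**Proposition 6.** Let $f:Y\to[-d^2,d^2]$, and let $v_y\in\mathbb R^t$ be unit vectors. Then
$$\big\|\mathbb E\,f(y)\,A^y\otimes(v_y\otimes v_y)\big\|_*\lesssim p^{-1/2}M^{-23.7}\,(\mathbb E|f|+1).$$

We first prove a version with Gaussian vectors in place of $v_y$. Put
$$\beta=(\sqrt t/L)^{1/3}=\Theta(M^{-76.4}).$$

**Lemma 7.** Let $\nu'\le d^3\nu$ be a distribution and let $\psi:Y\to[-1,1]$. Let $(y,G,G')$ have any joint distribution in which $y\sim\nu'$ and $(G,G')$ is standard Gaussian in $\mathbb R^t\times\mathbb R^t$. Define the $t\times t$ matrices
$$\Psi_x=\mathbb E\big[\psi(y)\sqrt p\,A(x,y)\,G\,G'^{\mathsf T}\big].$$
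Then $\mathbb E_x\|\Psi_x\|_F^2\lesssim\beta^2$.

*Proof.* The products $G_iG'_j$ are orthonormal, so Bessel's inequality gives $\|\Psi_x\|_F\le1$ for all $x$.

Let $E$ be the column space of $A$ with the supremum norm. The $E$-valued function $\mathbb E[\psi(y)\sqrt pA^y\mid G,G']$ has norm at most $1$ everywhere. Apply (T1) in the variable $G$ and then in $G'$. For independent standard Gaussian vectors $g,g'$, this gives
$$\mathbb E_{g,g'}\max_x|g^{\mathsf T}\Psi_xg'|\lesssim1.$$
By Markov's inequality, with probability at least $0.9$ the vector $g$ is *good*, meaning that
$$|g|^2\le20t\qquad\text{and}\qquad\mathbb E_{g'}\max_x|\langle\Psi_x^{\mathsf T}g,g'\rangle|\lesssim1.$$

The function $\alpha(x)=\sqrt pA(x,\nu')$ has mean zero under $\mu$. Apply (S1) to $\nu'$ and to $\mu$ conditioned on $\{\alpha<0\}$. This shows that the negative part of $\alpha$ has mean $\lesssim1/L$, and so the positive part does too. Thus
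$$X_0=\{x:\alpha(x)>\beta^{-2}/L\}\qquad\text{satisfies}\qquad\mu(X_0)\lesssim\beta^2.$$

Fix a good $g$. By (T2), we can partition $X\setminus X_0$ into $N$ parts, with $\log N\lesssim\beta^{-2}$, such that on each part the vectors $\Psi_x^{\mathsf T}g$ have diameter at most $2\beta$. Discard the parts of measure less than $\beta^2/N$. Their total measure is at most $\beta^2$.

Let $\mu'$ be $\mu$ conditioned on a remaining part. Then $D(\mu'\|\mu)\lesssim\beta^{-2}$ and $\sqrt pA(\mu',\nu')\le\beta^{-2}/L$. For a unit vector $w\in\mathbb R^t$,
$$\langle\mathbb E_{\mu'}\Psi_x^{\mathsf T}g,w\rangle=\mathbb E_{\mu'\times\nu'}\sqrt pA(x,y)F(y),\qquad F(y)=\psi(y)\,\mathbb E\big[\langle G,g\rangle\langle G',w\rangle\mid y\big].$$
A product of two standard Gaussians has an exponential tail. Truncating the product inside the conditional expectation, we can write $F=F_1+F_2$ with $\|F_1\|_\infty\lesssim\sqrt t$ and $\mathbb E_{\nu'}|F_2|\le1/d$. Lemma 4(e) now gives
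$$|\mathbb E_{\mu'}\Psi_x^{\mathsf T}g|\lesssim\sqrt t\,\beta^{-2}/L+1/d\lesssim\beta.$$
Combining this with the diameter bound, we obtain a number $\beta'\lesssim\beta$ such that every good $g$ satisfies
$$\mu\{x:|\Psi_x^{\mathsf T}g|>\beta'\}\lesssim\beta^2.\tag{6}$$

For fixed $x$, the variable $|\Psi_x^{\mathsf T}g|^2$ has mean $\|\Psi_x\|_F^2$ and second moment at most $3\|\Psi_x\|_F^4$. By the Paley–Zygmund inequality, $|\Psi_x^{\mathsf T}g|\ge\|\Psi_x\|_F/2$ with probability at least $3/16$. So with probability at least $3/16-0.1>0$, this holds and $g$ is good. Averaging (6) over good $g$ gives
$$\mu\{x:\|\Psi_x\|_F>2\beta'\}\lesssim\beta^2.$$
Since $\|\Psi_x\|_F\le1$ for all $x$, the lemma follows. ∎

*Proof of Proposition 6.* Put $\nu'=(|f|+1)\nu/(\mathbb E|f|+1)$ and $\psi=f/(|f|+1)$. Then $\nu'\le d^3\nu$, and we must show that
$$\big\|\mathbb E_{\nu'}\psi(y)\,A^y\otimes(v_y\otimes v_y)\big\|_*\lesssim p^{-1/2}M^{-23.7}.\tag{7}$$

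Draw $y\sim\nu'$. Let $W,W'$ be Brownian motions in $\mathbb R^t$, independent of each other and of $y$. Observe the path
$$O_s=s(v_y,v_y)+(W_s,W'_s),\qquad0\le s\le\tau.$$
Define
$$m=\frac1\tau\int_0^\tau\mathbb E[v_y\mid O_{[0,s]}]\,ds,\qquad \gamma=\frac{W_\tau}{\sqrt\tau},\qquad\gamma'=\frac{W'_\tau}{\sqrt\tau}.$$
The vector $m$ is a function of the path $O$, and $|m|\le1$. By (T4), $I(y;O)\le\tau$, and the pair
$$G=\sqrt\tau\,(v_y-m)+\gamma,\qquad G'=\sqrt\tau\,(v_y-m)+\gamma'$$
is standard Gaussian in $\mathbb R^t\times\mathbb R^t$.

Expand $G\otimes G'$ and use $\mathbb E[\gamma\otimes\gamma'\mid y]=0$. This gives
$$v_y\otimes v_y=\frac{\mathbb E[G\otimes G'\mid y]}\tau+\mathbb E\big[m\otimes v_y+(v_y-m)\otimes m\mid y\big]-\frac{\mathbb E\big[\gamma\otimes(v_y-m)+(v_y-m)\otimes\gamma'\mid y\big]}{\sqrt\tau}.$$
We bound the contribution of each of the three terms to (7).

*First term.* The resulting operator has rank at most $d$. By Lemma 7, its Frobenius norm is $\lesssim p^{-1/2}\beta/\tau$. Its trace norm is therefore
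$$\lesssim p^{-1/2}\sqrt d\,\beta/\tau\lesssim p^{-1/2}M^{50.4-76.4}=p^{-1/2}M^{-26}.$$

*Second term.* Condition on $O$. Then $m$ is fixed, and $y$ has a posterior law $\nu_O$. Tensoring with the fixed vector $m$ does not increase the trace norm. So it suffices to bound
$$\|\mathbb E_{\nu_O}\psi(y)A^y\otimes u_y\|_*\qquad\text{for }u_y=v_y\text{ and for }u_y=v_y-m.$$
This operator has rank at most $t$. Let $\Pi$ be the orthogonal projection onto its range. Since $|u_y|\le2$, its trace norm is at most
$$2\,\mathbb E_{\nu_O}|\Pi A^y|\le2\|\Pi\tilde\Sigma_{\nu_O}\|_F\lesssim\frac{\sqrt t}L+M\sqrt{\frac{D(\nu_O\|\nu)+1}L},$$
by Lemma 4(c) and (d). Moreover,
$$\mathbb E_OD(\nu_O\|\nu)=I(y;O)+D(\nu'\|\nu)\le\tau+3\log d.$$
After averaging over $O$, the contribution is $\lesssim\beta^3+M\sqrt{\tau/L}\lesssim M^{-23.7}$.

*Third term.* Given $y$, the vectors $\gamma$ and $\gamma'$ are standard Gaussian. By Bessel's inequality, the third term has norm at most $4/\sqrt\tau$ for each $y$. Since $|A^y|\le\sqrt2$, its contribution is $O(\tau^{-1/2})$, which is smaller than the other two bounds.

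Adding the three contributions proves (7). ∎

## 6. The Boolean identity

We now construct representations that contradict Proposition 5.

### 6.1 A quadratic representation

Let $P$ be the orthogonal projection of $L^2(\nu)$ onto $V$. On $V$ define
$$B=\sqrt d\,\Sigma+\mathbf 1\otimes\mathbf 1.$$
The rows of $A$ are orthogonal to $\mathbf 1$, and $\Sigma$ is positive definite on their span. So $B$ is positive definite on $V$, and $B^2$ has kernel $d\,\Gamma+1$. By Lemma 4(c), $\|B\|^2\lesssim pM^2$.

Choose
$$\theta(x)=B^{-1}\Big(A_x+\frac{a(x)}{\sqrt p}\mathbf 1\Big).$$
Then $\mathbb E|\theta|^2=\operatorname{rank}(A)/d+\mathbb Ea^2/p\le3$. For $\delta=\theta(x')-\theta(x)$ we have
$$B\delta=(Z_{x'}-Z_x)/\sqrt p,$$
where $Z_x$ denotes a row of $Z$. In particular $\theta$ is injective. Also $A_{x'}-A_x=P_0B\delta$, where $P_0$ is the projection that subtracts the mean. Note that $\Sigma P_0=\Sigma$.

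Since $Z$ is Boolean, the following identities hold pointwise:
$$(Z_{x'}-Z_x)^2=(1-2Z_x)(Z_{x'}-Z_x),\qquad (Z-q)(1-2Z)=-|Z-q|.$$
Multiplying the first by $A_x/p$ and using the second, we get
$$A_x\cdot(B\delta)^2=-\omega_x\cdot B\delta,\qquad\text{where }\omega_x(y)=\frac{|Z(x,y)-q(x,y)|}p.\tag{8}$$
By (S0), $\omega_x\ge1/2$ everywhere. Define $D_x:V\to V$ and $H_x,Q_x:V\otimes V\to V$ by
$$D_xu=P(\omega_x\cdot u),\qquad H_x(u\otimes u')=P(A_x\cdot Bu\cdot Bu'),\qquad Q_x=-D_x^{-1}H_x.$$
Then $\|D_x^{-1}\|\le2$. Applying $P$ to (8) gives
$$B\delta=Q_x(\delta\otimes\delta)\qquad\text{for every }x'\in X.\tag{9}$$
So $(P_0Q_x,0)$ is a representation at $x$.

Let $P_-$ and $P_+$ be the spectral projections of $B$ for the eigenvalues below $\varepsilon$ and at least $\varepsilon$, respectively. Put $c=2(1-p)\ge0.8$.

**Lemma 8.**
$$\mathbb E\|H_x\|_F^2\lesssim dM^3,\qquad \mathbb E\|H_x(P_-\otimes I)\|_F^2\lesssim dM^2\varepsilon^2,\qquad \mathbb E\|\Sigma(D_x-cI)\|_F^2\lesssim L^{-1/2}.$$

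*Proof.* We identify operators with their kernels on $Y\times Y$. The kernel of $P$ has $L^2$ norm at most $\sqrt d$.

Let $P'$ be $I$ or $P_-$. Sum over an orthonormal basis of $V\otimes V$, and use $\mathbb E_xA(x,y)A(x,y')=\Gamma(y,y')$. This gives
$$\mathbb E_x\|H_x(P'\otimes I)\|_F^2=\mathbb E_{y,y'}\Big[P(y,y')\,\Gamma(y,y')\,(B^2P')(y,y')\,\big(d\,\Gamma(y,y')+1\big)\Big].$$
By Lemma 4(b) with $m$ of order $\log d$, we have $|\Gamma|\lesssim1/L$ outside a set of measure $d^{-100}$. Outside that set, $|\Gamma(d\,\Gamma+1)|\lesssim M^2$. Everywhere, $|\Gamma|\le2$. The kernel of $B^2P'$ is bounded by $3d$ everywhere, because $0\preceq B^2P'\preceq B^2$. By Cauchy–Schwarz,
$$\mathbb E_x\|H_x(P'\otimes I)\|_F^2\lesssim\sqrt d\,\big(M^2\|B^2P'\|_F+d^{-40}\big).$$
The first two bounds follow, since $\|B^2\|_F\lesssim d/L=\sqrt d\,M$ and $\|B^2P_-\|_F\le\varepsilon^2\sqrt d$.

For the third bound, use the identity $|Z-q|=2q(1-q)+(1-2q)(Z-q)$. Together with (S0), it gives
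$$\omega_x=c+(1-2p)p^{-1/2}A_x+O(L^{-1/4})$$
pointwise. Since $\|\Sigma\|_F^2\le2$, the error term contributes $O(L^{-1/2})$. The middle term contributes at most a constant times
$$p^{-1}\,\mathbb E_{y,y'}\big[\Gamma(y,y')^2P(y,y')\big]\le p^{-1}\sqrt d\,\|\Gamma\|_4^2\lesssim M^3/L\le L^{-1/2}.\qquad∎$$

Apply (4) to the representation $(P_0Q_x,0)$. By Lemma 8,
$$\big(\mathbb E\|U_x\|_F^2\big)^{1/2}\lesssim1+\sqrt d\,M^{1.5}/k\lesssim M^{2.5}\,L/k.\tag{10}$$

### 6.2 Substituting the identity into itself

Fix $x$, and put $S=P_+B^{-1}Q_x$. Then $\|S\|_F\le\|Q_x\|_F/\varepsilon$, and (9) gives $P_+\delta=S(\delta\otimes\delta)$.

Let $R$ be the projection onto the span of the top $t$ left singular vectors of $S$, or onto the range of $S$ if its rank is smaller than $t$. Let $N=P_+-R$. Then
$$N\delta=NS(\delta\otimes\delta),\qquad \|NS\|\le\frac{\|Q_x\|_F}{\varepsilon\sqrt t}.$$
We have $P_+\otimes P_+=R\otimes R+N\otimes P_+ +R\otimes N$. Substituting for $N\delta$ on the right side of (9) therefore yields $B\delta=Q_x^{(2)}\delta^{\otimes2}+Q_x^{(3)}\delta^{\otimes3}$, where
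$$Q_x^{(2)}=Q_x(I-P_+\otimes P_+)+Q_x(R\otimes R),\qquad Q_x^{(3)}=Q_x\big((NS)\otimes P_+ +R\otimes(NS)\big).$$
So $(P_0Q_x^{(2)},P_0Q_x^{(3)})$ is a second representation at $x$. We claim that
$$\mathbb E\|\Sigma Q_x^{(2)}\|_*+k^{-1/2}\,\mathbb E\|\Sigma Q_x^{(3)}\|_*\lesssim LM^{-0.1}.\tag{11}$$
There are three pieces to bound. In the first two we use $\|\Sigma T\|_*\le\sqrt2\,\|T\|_F$.

**The cubic part.** We have $\|Q_x^{(3)}\|_F\le2\|Q_x\|_F^2/(\varepsilon\sqrt t)$. By Lemma 8,
$$k^{-1/2}\,\mathbb E\|\Sigma Q_x^{(3)}\|_*\lesssim\frac{dM^3}{\varepsilon\sqrt{tk}}\le\frac{L^2M^{5+2.1}}{LM^{7.2}}=LM^{-0.1}.$$

**The small eigenvalues of $B$.** We have $I-P_+\otimes P_+=P_-\otimes I+P_+\otimes P_-$, and $H_x$ is symmetric in its two arguments. By Lemma 8,
$$\mathbb E\|\Sigma Q_x(I-P_+\otimes P_+)\|_*\lesssim\sqrt d\,M\varepsilon=LM^{-0.1}.$$

**The exceptional subspace.** Since $D_x^{-1}=c^{-1}I-c^{-1}(D_x-cI)D_x^{-1}$,
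$$\|\Sigma Q_x(R\otimes R)\|_*\lesssim\|\Sigma H_x(R\otimes R)\|_*+\|\Sigma(D_x-cI)\|_F\,\|H_x\|_F.$$
By Lemma 8 and Cauchy–Schwarz, the last term has mean $\lesssim L^{-1/4}\sqrt d\,M^{1.5}=LM^{-117.5}$.

For the first term, let $(e_i)$ be an orthonormal basis of the range of $R$. Put $u_y=\big((Be_i)(y)\big)_i\in\mathbb R^t$, padding with zeros if necessary. Since $\Sigma^2=A^*A$ and $AP=A$,
$$\|\Sigma H_x(R\otimes R)\|_*=\|AH_x(R\otimes R)\|_*=\big\|\mathbb E_y\,A(x,y)\,A^y\otimes(u_y\otimes u_y)\big\|_*.$$
Write $u_y=|u_y|v_y$ with $v_y$ a unit vector, and let $f(y)=A(x,y)|u_y|^2$. We have
$$|u_y|^2\le d\,\Gamma(y,y)+1\le3d,\qquad \mathbb E|u_y|^2\le t\|B\|^2\lesssim tpM^2.$$
Since $|A(x,y)|\le p^{-1/2}\le\sqrt{5d}$, it follows that $|f|\le d^2$ and $\mathbb E|f|+1\lesssim\sqrt p\,tM^2$. Proposition 6 gives, for every $x$,
$$\|\Sigma H_x(R\otimes R)\|_*\lesssim tM^{2-23.7}\lesssim LM^{-0.1}.$$
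This completes the proof of (11).

### 6.3 Conclusion

*Proof of Theorem 1.* Recall that $L/k=M^{7.2}$. By (4) and (11),
$$\mathbb E\|U_x\Sigma\|_*\lesssim1+M^{-0.1}L/k\lesssim M^{-0.1}L/k.$$
Since $M\sqrt{k/L}=M^{-2.6}$, inequality (10) shows that the second term on the right of (3) is also $\lesssim M^{-0.1}L/k$. Thus (3) gives
$$M^{0.1}\lesssim1.$$
This is false for large $d$, because $M=d^{1/962}$. Hence the sparse case of Section 3 must occur, and it yields the required rectangle. ∎

*Proof of Corollary 2.* Complementing a Boolean matrix changes its rank by at most one. So Theorem 1 gives every Boolean matrix of rank $r$ a monochromatic rectangle of density $2^{-\gamma(r)}$, with $\gamma(r)=O(r^{0.499})$. By the theorem of Nisan and Wigderson [NW95], in the form given in [Lov16], the communication complexity is then
$$O\Big(\log^2r+\sum_{i=0}^{\log_2r}\gamma(r/2^i)\Big)=O(r^{0.499}).$$
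This is part 1.

If $c(r)$ is the largest communication complexity at rank at most $r$, then a graph of rank $r$ has chromatic number at most $2^{c(r+1)}$ [LS88, ST23]. This gives part 2.

For part 3 we follow the reduction of [SS22]. Form the matrix of inner products between the points and one normal vector from each block. It has rank at most $d$, and each column takes at most $j$ values. A submatrix with constant columns gives a biclique whose density is at least $1/j$ times that of the submatrix.

For $j=2$, shift and rescale the columns to obtain a Boolean matrix of rank at most $d+1$, and take a monochromatic rectangle.

For $j=3$, shift and rescale so that every nonconstant column contains both $0$ and $1$. Apply $z\mapsto z(z-1)$ to every entry. The new matrix has rank $O(d^2)$ and at most two values in each column. By the case $j=2$, it has a submatrix of density $e^{-O(d^{0.998})}$ with constant columns. On that submatrix the original matrix has at most two values in each column, and a second application of the case $j=2$ finishes the proof. ∎

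## References

- [BKS17] B. Barak, P. Kothari, D. Steurer. Quantum entanglement, sum of squares, and the log rank conjecture. STOC 2017.
- [Eld13] R. Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. *Geom. Funct. Anal.* 23 (2013).
- [GL14] D. Gavinsky, S. Lovett. En route to the log-rank conjecture: new reductions and equivalent formulations. ICALP 2014.
- [GPW18] M. Göös, T. Pitassi, T. Watson. Deterministic communication vs. partition number. *SIAM J. Comput.* 47 (2018).
- [HMST24] Z. Hunter, A. Milojević, B. Sudakov, I. Tomon. Disjoint pairs in set systems and combinatorics of low rank matrices. arXiv:2411.13510.
- [HW94] P. Hausladen, W. Wootters. A "pretty good" measurement for distinguishing quantum states. *J. Modern Optics* 41 (1994).
- [KM24] P. Kothari, P. Manohar. An exponential lower bound for linear 3-query locally correctable codes. STOC 2024.
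- [LiS01] R. Liptser, A. Shiryaev. *Statistics of Random Processes I*, 2nd ed. Springer, 2001.
- [Lov16] S. Lovett. Communication is bounded by root of rank. *J. ACM* 63 (2016).
- [LS88] L. Lovász, M. Saks. Lattices, Möbius functions and communication complexity. FOCS 1988.
- [LT91] M. Ledoux, M. Talagrand. *Probability in Banach Spaces*. Springer, 1991.
- [NC00] M. Nielsen, I. Chuang. *Quantum Computation and Quantum Information*. Cambridge University Press, 2000.
- [NW95] N. Nisan, A. Wigderson. On rank vs. communication complexity. *Combinatorica* 15 (1995).
- [Pab26] C. Pabbaraju. Optimal unambiguous DNFs and Alon–Saks–Seymour. arXiv:2608.02533.
- [Pis89] G. Pisier. *The Volume of Convex Bodies and Banach Space Geometry*. Cambridge University Press, 1989.
- [SS22] N. Singer, M. Sudan. Point-hyperplane incidence geometry and the log-rank conjecture. *ACM Trans. Comput. Theory* 14 (2022). arXiv:2101.09592.
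- [ST23] B. Sudakov, I. Tomon. Matrix discrepancy and the log-rank conjecture. arXiv:2311.18524.
- [Zha26] S. Zhang. Parity decision trees of depth $O(4^d\log\|\hat f\|_1)$ for Boolean functions $f$ of $\mathbb F_2$-degree $d$. arXiv:2611.03452.
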